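\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\F}{\mathsf F}
\newcommand{\K}{\mathsf K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\tW}{\widetilde W}
\newcommand{\Bcc}{\mathcal B_{\operatorname{cc}}}
\newcommand{\cBcc}{\check{\mathcal B}_{\operatorname{cc}}}
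\newcommand{\sph}{\mathrm{sph}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Brane quantization and modular duality for Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
According to Gukov--Witten, the endomorphisms of the canonical coisotropic A-brane on a holomorphic symplectic manifold form a non-formal quantization of that manifold. At $\hbar=1/k$, mirror symmetry should identify this quantization with the endomorphism algebra of a vector bundle. This is known for SYZ fibrations without singular fibers and for $A_n$-resolutions.

We prove a mirror theorem for the K-theoretic Coulomb branch of an arbitrary reductive group and representation, valid for every real $\hbar>0$. It states that the holomorphic completions of the extended quantized Coulomb branch algebras at $\hbar$ and at $1/\hbar$ are Morita equivalent. The masses are arbitrary, and no Diophantine condition is imposed. The bimodule is built from entire functions divisible by double gamma functions. When $\hbar=1/k$, the mirror is smooth and the group has torsion-free fundamental group, we obtain a holomorphic vector bundle of rank $k^n$ whose endomorphism algebra is the quantization. For irrational $\hbar$ and generic parameter, the theorem identifies the Banach representations of two modular dual spherical double affine Hecke algebras.
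\end{abstract}

\section{Introduction}

\subsection{Background and the main result}

Kapustin--Orlov \cite{KO} found that homological mirror symmetry calls for A-branes supported on coisotropic submanifolds. The basic example lives on a holomorphic symplectic manifold $(X,\Omega_X)$: a line bundle with curvature $k\re\Omega_X$ is a space-filling A-brane $\Bcc^{(k)}$ for the symplectic form $k\im\Omega_X$. Gukov--Witten \cite{GW} proposed that
\begin{itemize}
\item $\Hom_A(\Bcc^{(k)},\Bcc^{(k)})$ quantizes the holomorphic functions on $X$, with $\hbar=1/k$ an actual number in good cases;
\item the geometric quantizations of Lagrangian branes are modules over this algebra.
\end{itemize}

Chan--Leung--Li--Suen--Yau \cite{CLLSY} carried out this proposal when $X$ has an SYZ fibration \cite{SYZ} without singular fibers. They defined the algebra by a non-formal star product, constructed a mirror vector bundle $\check E^{(k)}$, and identified the algebra with $H^*(\check X,\End\check E^{(k)})$. Suen--Yau \cite{SY} then treated $A_n$-resolutions, which are surfaces with nodal fibers, by gluing quantum tori across walls.

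Two questions remain. The spaces to which brane quantization is usually applied, such as character varieties and monopole moduli spaces, have large dimension and far more complicated singular fibers. Does the mirror isomorphism hold there? Moreover, the star product makes sense for all real $\hbar$. What is its mirror when $1/\hbar$ is not an integer?

We answer both questions for the K-theoretic Coulomb branches of Braverman--Finkelberg--Nakajima \cite{BFN}. To a reductive group $G$ of rank $n$, a representation $N$ and masses $\mu$, they attach an affine Poisson variety $X=X(G,N,\mu)$ of dimension $2n$, together with a quantization $\A^\sph$ depending on $q=\exp(2\pi\sqrt{-1}\hbar)$. The variety is birational to the semi-flat space $(T\times T^\vee)/W$. Examples include multiplicative hypertoric varieties, relativistic Toda spaces, and $GL_n$-character varieties of the once-punctured torus.

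The algebra $\A^\sph$ is a corner of a larger algebra $\A$, which is the K-theoretic form of Webster's extended category \cite{Web1}. We write $\widehat\A$ for its Arens--Michael envelope. This completion is the noncommutative version of passing from polynomials to all holomorphic functions. We write $\check\A$ for the algebra with dual parameters, in which $\hbar$ is replaced by $1/\hbar$; see \eqref{eq:dual}.

\begin{theorem}[=Theorem \ref{thm:morita}]\label{thm:A}
For every $G$ and $N$, all masses and every real $\hbar>0$, the algebras $\widehat\A$ and $\widehat{\check\A}$ are Morita equivalent. In particular, $\A$ and $\check\A$ have equivalent categories of Banach representations, and equivalent categories of finite-dimensional representations.
\end{theorem}

Thus the mirror of the quantization at $\hbar$ is the quantization at $1/\hbar$. When $\hbar=1/k$ the dual value of $q$ is $1$, and the mirror becomes the commutative variety $\check X=X(G,N^*,\mu^{-k})$. We set
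\[
\Hom_A(\Bcc^{(k)},\Bcc^{(k)}):=\widehat{\A^\sph}\qquad(\hbar=1/k).
\]
For $G$ a torus and $N=0$, this is the algebra that \cite{CLLSY} assigns to $(\C^\times)^{2n}$.

\begin{theorem}[=Theorem \ref{thm:mirror}]\label{thm:B}
Suppose that $\pi_1(G)$ is torsion-free and that $\check X$ is a smooth symplectic variety. Then there is a holomorphic vector bundle $\cBcc^{(k)}=\check E^{(k)}$ of rank $k^n$ on $\check X$ with
\[
\Hom_A(\Bcc^{(k)},\Bcc^{(k)})\cong\Hom_B(\cBcc^{(k)},\cBcc^{(k)}):=H^*(\check X,\End\check E^{(k)}).
\]
The fibers of $\check E^{(k)}$ are exactly the simple $\A^\sph$-modules.
\end{theorem}

For singular $\check X$, Theorem \ref{thm:A} still applies, with $\check\A$ taking the place of $\C[\check X]$. For irrational $\hbar$ and generic masses, the equivalence holds for the algebras $\A^\sph$ themselves (Corollary \ref{cor:generic}). This covers spherical double affine Hecke algebras of all types.

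\subsection{The mirror bimodule}

We illustrate the construction for $G=\C^\times$ and $N=\C^d$. Write $\hbar=a/b$. Then $X$ is the surface $xy=\prod_i(1-\mu_iz)$, and $\A^\sph$ acts on functions of one complex variable by
\[
z\psi=\exp(2\pi\sqrt{-1}t/b)\,\psi,\qquad (y\psi)(t)=\psi(t-a),\qquad (x\psi)(t)=\textstyle\prod_i(1-\mu_iz)\,\psi(t+a).
\]
The dual algebra acts through $\exp(2\pi\sqrt{-1}t/a)$ and shifts by $b$. The bimodule consists of the entire functions that decay faster than every exponential on horizontal strips and are divisible by $d$ reciprocal double gamma functions with periods $a,b$. For $d=0$ and $(a,b)=(1,k)$, these are the holomorphic sections in the Weil--Brezin model of \cite{CLLSY}, with $t=-\sqrt{-1}k\check z_1$.

The main difficulty is to show that such a bimodule is invertible. The double sine function has an interval of length $a+b$ free of zeros and poles. Objects of the extended categories are labelled by real points $\eta$ and $\check\eta$, and we choose them so that $\eta+\check\eta\approx\re t$. The rounding errors on the two sides are less than $a$ and $b$, so all the double gamma functions are evaluated in this interval simultaneously.

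\subsection{The mirror isomorphism}

For nonabelian $G$ the algebra also contains Demazure operators. When $\hbar$ is irrational, their poles are dense in real hypersurfaces, and small denominators obstruct a direct treatment. We avoid them in two steps. First, we show that $\A$ is determined over its abelian part by relations which are \emph{linear} in the Demazure operators. Second, we move a single Demazure operator across the bimodule by an explicit formula, and check that linear relations survive completion.

The semi-flat bimodule is a holomorphic version of the one in Rieffel's Morita equivalence of rotation algebras \cite{Rie}. The symmetry $\hbar\leftrightarrow1/\hbar$ is Faddeev's modular duality \cite{Fad}, which Fock--Goncharov \cite{FG} realized for cluster varieties by commuting actions of unbounded operators. Entire wavefunctions are used to represent quantum cluster algebras at integer level in the recent preprint \cite{Clu}. At roots of unity, Azumaya properties of related algebras were proved in \cite{VV,Gan,GJS}, and the resulting sheaves on Coulomb branches were predicted in \cite{GMNY}. The analogous additive theory in characteristic $p$ is due to Webster \cite{Web2}.

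As in \cite{CLLSY}, the A-model algebra is introduced by a definition. We call $\check X$ the mirror in accordance with the expected self-mirror property of these spaces, which is known for multiplicative hypertoric varieties \cite{GMW}. We do not construct Lagrangian fibrations for general $G$, and we make no comparison with Floer theory. Our spaces are affine, so the compact examples of \cite{CLLSY} and the resolutions of \cite{SY} are not special cases.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the functional analysis. Section \ref{sec:algebra} defines $\A$ and proves the presentation by linear relations. Section \ref{sec:bimodule} constructs the bimodule. Section \ref{sec:mirror} proves the two main theorems.

\subsection{Setup and notations}

Let $G$ be a connected complex reductive group of rank $n$, with Weyl group $W$ and cocharacter lattice $Y$. Put $\ft=Y\otimes\R$ and $V=Y\otimes\C$. Fix a $W$-invariant inner product on $\ft$ and extend it bilinearly to $V$. Let $N=\bigoplus_jN_j$ be a finite-dimensional representation, with weights $\chi_i$ listed with multiplicity.

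A \emph{datum} $(a,b,N,m,\epsilon)$ consists of periods $a,b>0$ and numbers $m_i\in\C$, $\epsilon_i\in\R$ which depend only on the summand $N_j$ containing $\chi_i$. The \emph{dual datum} is
\begin{equation}\label{eq:dual}
(b,\,a,\,N^*,\,-m,\,\check\epsilon),\qquad\check\epsilon_i:=\epsilon_i-\re m_i.
\end{equation}
This operation is an involution. A check mark indicates an object attached to the dual datum.

\begin{assumption}\label{assumption}
For all $i$, we have $\epsilon_i\notin a\Q$ and $\check\epsilon_i\notin b\Q$.
\end{assumption}

This excludes countably many values of the auxiliary parameters $\epsilon_i$, and puts no condition on $a,b,m$. We use the following notations.
\begin{itemize}
\item $\ee(u)=\exp(2\pi\sqrt{-1}u)$, $\hbar=a/b$, $q=\ee(\hbar)$ and $\mu_i=\ee(m_i/b)$.
\item $T=V/bY$ and $R=\C[T]$. For a weight $\chi$ and $c\in a\Z$, put $z^{\chi-c}=\ee((\chi(t)-c)/b)\in R$.
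\item $\tau_v$ is translation by $v$. The group $\tW=aY\rtimes W$ acts on $V$, $\ft$ and $T$, and on functions by $w(f)=f\circ w^{-1}$. We put $|w|=|w(0)|$, and write $\K=\C(T)\rtimes\tW$ for the formal crossed product.
\item An \emph{affine root} is $\beta=\alpha-c$, with $\alpha$ a root and $c\in a\Z$. Its reflection is $s_\beta\in\tW$, and its Demazure operator is $\partial_\beta=(1-z^\beta)^{-1}(1-s_\beta)\in\K$.
\item For compact $K\subset\ft$, put $\|f\|_K=\sup_{\im t\in K}|f(t)|$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Arens--Michael envelopes and Morita equivalence}

An \emph{Arens--Michael algebra} is a complete algebra whose topology is defined by submultiplicative seminorms. The \emph{envelope} $\widehat\A$ of an algebra $\A$ is its completion with respect to all such seminorms. A \emph{Banach module} is a Banach space with an action by bounded operators; for a topological algebra, we require continuity in the operator norm. The algebras $\A$ and $\widehat\A$ have the same Banach modules, and the operator norms on these modules define the topology of $\widehat\A$. For an affine variety $Z$, the envelope of $\C[Z]$ is the algebra $\cO(Z)$ of holomorphic functions \cite{Pir}.

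\begin{definition}
An idempotent $f$ of an Arens--Michael algebra $\cL$ is \emph{topologically full} if $1=\sum_j\lambda_jx_jfy_j$ for bounded sequences $x_j,y_j\in\cL$ and scalars with $\sum|\lambda_j|<\infty$. Two Arens--Michael algebras are \emph{Morita equivalent} if they are the corners of some $\cL$ defined by two complementary, topologically full idempotents.
\end{definition}

\begin{lemma}\label{lem:morita}
Let $f\in\cL$ be topologically full.
\begin{enumerate}
\item The functor $M\mapsto fM$ is an equivalence from Banach $\cL$-modules to Banach $f\cL f$-modules. It restricts to an equivalence on finite-dimensional modules.
\item For any idempotent $f'$, the algebra $f'\cL f'$ is the algebra of continuous right $f\cL f$-linear endomorphisms of $f'\cL f$.
\end{enumerate}
If $f$ is a full idempotent of an abstract algebra $\A$, that is $\A f\A=\A$, then $f\widehat\A f=\widehat{f\A f}$.
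\end{lemma}

\begin{proof}
Any Banach module factors through $L$ or $fLf$, where $L$ is the Banach completion of $\cL$ in one seminorm. In $L$ a partial sum of the series is invertible, so $1=\sum_{j\le r}x'_jfy_j$. Ordinary Morita theory now applies. The inverse functor sends $M$ to the image of the idempotent matrix $(fy_ix'_jf)$ on $M^r$, which is a Banach space. This proves (1), and the same formula proves the last assertion. For (2), an endomorphism $F$ is left multiplication by $\sum_j\lambda_jF(f'x_jf)y_jf'$, and this element is unique by fullness.
\end{proof}

\subsection{Holomorphic functions on $T$}

By a \emph{linear factor} we mean a function $1-z^\beta$, or a function $1-\mu_iz^{\chi_i-c}$ with $\chi_i\ne0$.

\begin{lemma}\label{lem:division}
For each compact $K$ there are a compact $K'$ and a constant $C$ such that $\|h\|_K\le C^d\|gh\|_{K'}$ whenever $h\in\cO(T)$ and $g$ is a product of $d$ linear factors.
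\end{lemma}

\begin{proof}
Choose a finite set $K'$ whose convex hull contains $K$, and which avoids the hyperplanes $\alpha=0$ and $\chi_i+\im m_i=0$ for $\chi_i\neq0$. Since $|q|=1$, all linear factors are uniformly bounded below on $\im t\in K'$. By the three lines theorem, $\|h\|_K\le\|h\|_{K'}$.
\end{proof}

\begin{lemma}\label{lem:cartan}
Let $J\subset\cO(T)$ be an ideal without common zeros. If $J$ is the image of a Fr\'echet space under a continuous linear map, then $J=\cO(T)$.
\end{lemma}

\begin{proof}
By Baire's theorem, for any countable set of points there is an element of $J$ vanishing at none of them. Apply this to one point in each irreducible component of the common zero set of the elements chosen so far. After $n+1$ steps we have elements of $J$ with no common zero. They generate the unit ideal by Cartan's Theorem B.
\end{proof}

\section{Non-formal quantization on $\Bcc$}\label{sec:algebra}

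We define the algebra $\A$ by explicit difference operators in Subsection \ref{ss:def}. Subsection \ref{ss:pres} states its basis and presentation, and Subsection \ref{ss:ex} gives examples. The proof of the presentation is postponed to Subsection \ref{ss:proof}.

\subsection{The extended category}\label{ss:def}

The \emph{root walls} in $\ft$ are the hyperplanes $\beta=0$. The \emph{matter walls} are the hyperplanes $\chi_i+\epsilon_i=c$ with $c\in a\Z$. By Assumption \ref{assumption}, no matter wall contains a nonempty intersection of root walls.

Let $\ft^\circ$ be the complement of the matter walls. For $\eta\in\ft^\circ$, let $c_i(\eta)$ be the largest element of $a\Z$ below $\chi_i(\eta)+\epsilon_i$. Put
\[
p_{\eta,\xi}=\prod_i\ \prod_{c\in a\Z,\ c_i(\xi)<c\le c_i(\eta)}(1-\mu_iz^{\chi_i-c}).
\]
Then $w(p_{\eta,\xi})=p_{w\eta,w\xi}$ for $w\in\tW$. Moreover $p_{\eta,\xi}$ divides $p_{\eta,\zeta}p_{\zeta,\xi}$, with equality if no matter wall separates $\zeta$ from both $\eta$ and $\xi$.

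\begin{definition}\label{def:A}
Let $\B$ be the category with set of objects $\ft^\circ$, in which the morphisms from $\xi$ to $\eta$ are
\[
\B(\eta,\xi)=\bigoplus_{w\in\tW}R\,p_{\eta,w\xi}\,w\subset\K.
\]
Let $\A$ be the category generated by $\B$ and by the elements $\partial_\beta\in\A(\zeta,\zeta)$ for all pairs $(\zeta,\beta)$ with $\beta(\zeta)=0$. Let $\F\subset\A$ be the $\B$-bimodule generated by $\B$ and these elements.
\end{definition}

The morphism $w\colon\xi\to w\xi$ is invertible, and so is the morphism $1$ between two points in the same component of $\ft^\circ$. There are therefore finitely many isomorphism classes of objects, and of pairs $(\zeta,\beta)$. We fix a finite set of objects which contains $0$ and represents all of these classes, and we also write $\A,\B,\F$ for the direct sums of the morphism spaces between them. Then $\A$ is a finitely generated unital algebra, and $\F$ is generated as a bimodule by $1$ and finitely many Demazure operators $\partial_1,\dots,\partial_r$. We put
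\[
e=\frac1{|W|}\sum_{w\in W}w\in\B(0,0),\qquad\A^\sph=e\A e.
\]

The following identities hold in $\F$, where $s=s_\beta$ and $f\in R$:
\begin{equation}\label{eq:linear}
\begin{gathered}
w\partial_\beta w^{-1}=\partial_{w\beta},\qquad\partial_\beta s=-\partial_\beta,\qquad s\partial_\beta=z^\beta\partial_\beta=-\partial_{-\beta},\qquad(1-z^\beta)\partial_\beta=1-s,\\
\partial_\beta f=f\partial_\beta+\partial_\beta(f)s=s(f)\partial_\beta+\partial_\beta(f).
\end{gathered}
\end{equation}
All the definitions make sense, with $\epsilon/a$ fixed, when $q$ or the $\mu_i$ are indeterminates. In that case we adjoin them and their inverses to $R$.

\subsection{A basis and a presentation}\label{ss:pres}

\begin{lemma}\label{lem:slide}
Let $\zeta,\zeta'\in\ft^\circ$ lie on the wall of $\beta$, and suppose $p_{\eta,\zeta}p_{\zeta,\xi}=p_{\eta,\xi}$. Put $h=p_{\eta,\zeta'}p_{\zeta',\xi}/p_{\eta,\xi}$ and $s=s_\beta$. Then
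\[
p_{\eta,\zeta'}\,\partial_\beta\,p_{\zeta',\xi}-h\,p_{\eta,\zeta}\,\partial_\beta\,p_{\zeta,\xi}\in R\,p_{\eta,s\xi}\,s.
\]
\end{lemma}

\begin{proof}
The coefficient of $1\in\tW$ vanishes. The coefficient of $s$ is
\[
(1-z^\beta)^{-1}\big(h\,p_{\eta,\zeta}p_{\zeta,s\xi}-p_{\eta,\zeta'}p_{\zeta',s\xi}\big).
\]
The numerator is divisible by $p_{\eta,s\xi}$. It is also divisible by $1-z^\beta$, because $p_{\zeta,s\xi}=s(p_{\zeta,\xi})\equiv p_{\zeta,\xi}$ modulo $1-z^\beta$, and likewise for $\zeta'$. When the $\mu_i$ are indeterminates these two divisors are coprime. The general case follows by specialization.
\end{proof}

\begin{proposition}\label{prop:pres}
\begin{enumerate}
\item Let $\eta,\xi$ lie on no wall. Then $\A(\eta,\xi)$ is a free left $R$-module with a basis
\[
r_w=\frac{p_{\eta,w\xi}}{\prod_\beta(1-z^\beta)}\,w+\sum_{w'}f_{w'}w'\qquad(w\in\tW).
\]
The product runs over the affine roots that are positive at $\eta$ and negative at $w\xi$. Each $w'\xi$ in the sum is separated from $\eta$ by fewer root walls than $w\xi$ is. This also holds with indeterminate parameters, and the basis is compatible with specialization.
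\item Let $M$ be a $\B$-module. Every $\B$-bimodule map $\F\to\End(M)$ extending the action of $\B$ extends uniquely to an action of $\A$.
\end{enumerate}
\end{proposition}

Let $\mathsf H\subset\K$ be the subalgebra generated by $R$, $\tW$ and all the $\partial_\beta$; it is the algebra for $N=0$. Let $R'$ be obtained from $R$ by inverting all the $1-z^\beta$. When the $\mu_i$ are indeterminates,
\begin{equation}\label{eq:cap}
\A(\eta,\xi)=\mathsf H\cap\bigoplus_wR'\,p_{\eta,w\xi}\,w.
\end{equation}
Indeed, the right side is closed under composition and contains the generators. Conversely, take an element of the right side and expand it in the basis for $N=0$. A leading coefficient is divisible by $p_{\eta,w\xi}$, by coprimality. So we may subtract a multiple of $r_w$ and continue by induction.

\begin{remark}
Formula \eqref{eq:cap} describes $\A^\sph$ as the part of the pure gauge algebra which survives conjugation by a $q$-gamma class. Up to conventions, this is Teleman's description \cite{Tel} of the quantized K-theoretic Coulomb branch of \cite{BFN}; see also \cite{Kly}. For $0<\epsilon_i<a$ its masses are the $\mu_i$. We use this identification only to name our objects. All proofs rest on Definition \ref{def:A}.
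\end{remark}

At $q=1$ the algebra $\A^\sph$ lies in $e\K e$, which is commutative, and we put $X=\Spec\A^\sph$. By Proposition \ref{prop:pres}(1) the family in $q$ is flat, so it defines a Poisson bracket on $X$.

\subsection{Examples}\label{ss:ex}

\subsubsection{Focus-focus fibers}
For $G=\C^\times$, $N=\C^d$ and $0<\epsilon_i<a$, the algebra $\A^\sph$ is generated by $z^{\pm1}$, $y=\tau_a$ and $x=\prod_i(1-\mu_iz)\,\tau_{-a}$. The surface $X$ carries $\Omega_X=d\log x\wedge d\log z$. The map $(\log|z|,|x|^2-|y|^2)$ is a Lagrangian fibration for $\im\Omega_X$, with $d$ nodal fibers when the $|\mu_i|$ are distinct. Theorem \ref{thm:B} applies when the $\mu_i^k$ are distinct.

\subsubsection{Relativistic Toda spaces}
For simply connected $G$ and $N=0$, the variety $X$ is smooth and symplectic \cite{BFM,Tel}. Theorem \ref{thm:B} then applies for every $k$.

\subsubsection{Double affine Hecke algebras}
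For the adjoint representation, $\A^\sph$ is a spherical double affine Hecke algebra. If $G=GL_n$ and $\mu$ is not a root of unity, then $X$ is a smooth character variety of the once-punctured torus \cite{Obl,BEF}.

\subsection{The proof of the presentation}\label{ss:proof}

The argument follows the pattern of Webster's basis theorem \cite{Web1}. The additional point is that the braid relations follow from the linear relations. For finite Coxeter groups acting on a vector space, this is Lonergan's descent theorem \cite{Lon}. We give a direct proof in our setting.

\begin{proof}[Proof of Proposition \ref{prop:pres}]
Let $\mathsf U$ be the tensor algebra of $\F$ over $\B$, modulo the identification of $1\in\F$ with the unit. Every identity valid in $\F$ holds in $\mathsf U$. We show that $\mathsf U$ is spanned by elements $r_w$ whose images in $\K$ have the form in (1). These images are linearly independent. Hence $\mathsf U=\A$, which proves both statements.

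\textbf{Step (1): Quadratic and braid relations.}
By \eqref{eq:linear}, in $\mathsf U$ we have
\[
2\partial_\beta=\partial_\beta(1-s_\beta)=\partial_\beta(1-z^\beta)\partial_\beta=\partial_\beta^2-\partial_\beta s_\beta\partial_\beta=2\partial_\beta^2.
\]
Next let $\beta_1,\beta_2$ be simple roots of a rank two system of affine roots vanishing at $\zeta$. In this step write $s_i,\partial_i$ for their reflections and Demazure operators, and let $\ell$ be the order of $s_1s_2$. Put
\[
D=\partial_1\partial_2\partial_1\cdots-\partial_2\partial_1\partial_2\cdots\in\mathsf U(\zeta,\zeta),
\]
with $\ell$ factors in each product. The image of $D$ in $\K$ is zero \cite{Dem}. We claim that the ideal $J=\{f\in R:fD=0\}$ is all of $R$.

The left $R$-span of the alternating words of length less than $\ell$ injects into $\K$. Substitute $s_i=1-(1-z^{\beta_i})\partial_i$ in the relation $s_1s_2\cdots=s_2s_1\cdots$, and move functions to the left. We find that $\Delta D$ lies in this span, where $\Delta$ is the product of $1-z^\beta$ over the positive roots of the rank two system. Hence $\Delta\in J$.

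Since $\partial_i^2=\partial_i$, we have $\partial_1D=D(1-\partial_j)$, where $\partial_j$ is the last letter of $\partial_2\partial_1\cdots$. For $f\in J$ it follows that
\[
0=\partial_1fD=f\partial_1D+\partial_1(f)s_1D=\partial_1(f)s_1D.
\]
Multiplying on the left by $s_1$ gives $z^{\beta_1}\partial_1(f)D=0$. So $J$ is stable under $\partial_1$, and similarly under $\partial_2$. It is therefore stable under $s_1,s_2$ and all Demazure operators of the rank two system.

Let $t$ be a closed point of $\Spec R$. Let $W_t$ be the Weyl group of the roots in this system with $z^\beta(t)=1$, and write $\Delta=\Delta_t\Delta'$, where $\Delta_t$ collects the corresponding factors. The operator $\Delta_t^{-1}\sum_{w\in W_t}\operatorname{sgn}(w)w$ is a product of Demazure operators \cite{Dem}. It sends $\Delta$ to an element of $J$ whose value at $t$ is $|W_t|\Delta'(t)\ne0$. Thus $J=R$, and $D=0$.

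\textbf{Step (2): Galleries.}
Consider the chambers of the arrangement of all walls. To adjacent chambers $\eta,\eta'$ attach a morphism $\eta'\to\eta$. It is $p_{\eta,\eta'}$ across a matter wall, and it is $\partial_\beta$, with $\beta(\eta)>0$, across a root wall. Let $r_\gamma\in\mathsf U$ be the product of these morphisms along a gallery $\gamma$.

The morphism $1$ across a root wall equals $(1-z^\beta)\partial_\beta+s_\beta$. So $\mathsf U$ is generated by $R$, the isomorphisms $w$, and the $r_\gamma$. Let $\mathsf U_d$ be the span of the elements $fr_\gamma w$ in which $\gamma$ crosses at most $d$ root walls. By \eqref{eq:linear}, these subspaces exhaust $\mathsf U$, and $\mathsf U_d\mathsf U_{d'}\subset\mathsf U_{d+d'}$.

\textbf{Step (3): Straightening.}
Two minimal galleries with the same ends are related by flips around faces of codimension two \cite{Sal}. Consequently, a non-minimal gallery can be changed by flips into one that crosses some wall twice in succession. There are three kinds of flips.
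\begin{itemize}
\item If the face lies on no root wall, then $r_\gamma$ is unchanged.
\item If it lies on exactly one root wall, Lemma \ref{lem:slide} applies with $h=1$ to the two half-turns from $\xi$ to $\eta$. The difference lies in $\mathsf U_0$, since no root wall separates $\eta$ from $s_\beta\xi$.
\item If it lies on several root walls, then it lies on no matter wall. By \eqref{eq:linear}, the two half-turns give $(-1)^\ell\partial_1\partial_2\cdots w_0$ and $(-1)^\ell\partial_2\partial_1\cdots w_0$, where $w_0$ is the longest element. These agree by Step (1).
\end{itemize}
Crossing a matter wall twice in succession gives an element of $R$. Crossing a root wall twice gives $\partial_\beta\partial_{-\beta}=-\partial_\beta s_\beta\in\mathsf U_1$.

By induction on $d$ and on the length of the gallery, $\mathsf U(\eta,\xi)$ is spanned over $R$ by the elements $r_w=r_\gamma w$, where $\gamma$ is one chosen minimal gallery between $\eta$ and $w\xi$. Expand $r_w$ in $\K$. Taking the term $1$ from every $\partial_\beta$ gives the stated coefficient of $w$. Any other choice folds the gallery and lowers the number of root crossings.
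\end{proof}

\section{The mirror B-brane via double gamma functions}\label{sec:bimodule}

We first recall the semi-flat bimodule. We then impose divisibility conditions which account for the matter walls, and prove that the resulting bimodule is invertible. Finally, we move Demazure operators across it.

\subsection{The semi-flat bimodule}

Let $U$ be either $\ft$ or the complement $\ft^\reg$ of the hyperplanes $\alpha=0$. All functions in this subsection are holomorphic on $\{\im t\in U\}\subset V$. Let $K$ run over the $W$-invariant compact subsets of $U$, and let $\rho\ge0$.

Let $\mathcal T$ be the space of series $x=\sum_{\lambda\in aY}f_\lambda\tau_\lambda$ with $bY$-periodic coefficients, and let $\mathcal S$ be the space of functions $\psi$, for which all the seminorms
\[
\|x\|=\sup_{\im t\in K}\sum_{\lambda\in aY}\exp(\rho|\lambda|)\,|f_\lambda(t)|,\qquad
\|\psi\|=\sup_{\im t\in K}\sum_{\nu\in bY}\exp(\rho|\re t+\nu|)\,|\psi(t+\nu)|
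\]
are finite. Define $\check{\mathcal T}$ and $\check{\mathcal S}$ by exchanging $a$ and $b$. As spaces, $\mathcal S$ and $\check{\mathcal S}$ coincide. They consist of the functions which decay faster than every exponential on horizontal strips.

Put $\Per(h)=\sum_{\nu\in bY}\tau_\nu(h)$. For $f\tau_\lambda\in\mathcal T$, $g\tau_\nu\in\check{\mathcal T}$, $\psi\in\mathcal S$ and $\phi\in\check{\mathcal S}$, define
\[
(f\tau_\lambda)\cdot\psi=f\,\tau_\lambda(\psi),\qquad\psi\cdot(g\tau_\nu)=\tau_{-\nu}(g\psi),\qquad
\psi\cdot\phi=\sum_{\lambda\in aY}\Per\big(\psi\,\tau_\lambda(\phi)\big)\,\tau_\lambda.
\]
Define three further products by exchanging $a$ and $b$. These products are associative. For example, $(\psi\cdot\phi)\cdot\psi'$ and $\psi\cdot(\phi\cdot\psi')$ both equal $\sum_{\lambda,\nu}\psi(t-\nu)\phi(t-\nu-\lambda)\psi'(t-\lambda)$. The triangle inequality in the exponents shows that the seminorms are submultiplicative. We obtain a Fr\'echet Arens--Michael algebra
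\begin{equation}\label{eq:semiflat}
\begin{pmatrix}\mathcal T&\mathcal S\\\check{\mathcal S}&\check{\mathcal T}\end{pmatrix}\rtimes W.
\end{equation}

Take $U=\ft^\reg$, and replace each entry by a block of matrices indexed by the chosen objects of $\A$ and $\check\A$. Call the resulting algebra $\cL^\reg$. It contains $\A$ and $\check\A$ in its two diagonal blocks. In particular, $\A\to\widehat\A$ is injective.

\subsection{The correction by double gamma functions}

Let $\mathsf g$ be the canonical product of genus two with zeros at $-ja-j'b$, for $j,j'\ge0$, counted with multiplicity. Up to an exponential factor, it is the reciprocal of Barnes' double gamma function. It satisfies $|\mathsf g(u)|\le C\exp(C|u|^3)$.

For $l\ge0$, put $S_l(u)=\prod_{j=0}^{l-1}(1-\ee((u+ja)/b))$. Comparing zeros gives the divisibilities
\begin{equation}\label{eq:div}
\mathsf g(u+la)\mid\mathsf g(u),\qquad\mathsf g(u)\mid S_l(u)\,\mathsf g(u+la),\qquad S_l(u)\mid\mathsf g(u)\,\mathsf g(a+b-u-la).
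\end{equation}
For the last one, a zero $-ja+j'b$ of $S_l$ comes from the first factor if $j'\le0$, and from the second if $j'>0$. The same statements hold with $a$ and $b$ exchanged.

For objects $\eta$ of $\A$ and $\check\eta$ of $\check\A$, put
\[
u_i=\chi_i(t)+m_i-c_i(\eta)+\check c_i(\check\eta)+b,\qquad
\Gamma_{\eta,\check\eta}=\prod_i\mathsf g(u_i),\qquad\check\Gamma_{\check\eta,\eta}=\prod_i\mathsf g(a+b-u_i).
\]
The involution \eqref{eq:dual} exchanges $u_i$ and $a+b-u_i$, so the construction is symmetric. For $\lambda\in aY$, $\nu\in bY$ and $w\in W$,
\begin{equation}\label{eq:equiv}
\tau_{\lambda+\nu}w(\Gamma_{\eta,\check\eta})=\Gamma_{w\eta+\lambda,\,w\check\eta+\nu}.
\end{equation}
If $c_i(\eta)=c_i(\xi)+la$ with $l\geq0$, then replacing $\eta$ by $\xi$ adds $la$ to $u_i$, and the $i$-th factor of $p_{\eta,\xi}$ is $S_l(u_i)$. Applying \eqref{eq:div} and its counterpart with $a,b$ exchanged to each $i$, we get
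\begin{equation}\label{eq:div2}
\Gamma_{\eta,\check\eta}\mid p_{\eta,\xi}\,\Gamma_{\xi,\check\eta},\qquad
\Gamma_{\eta,\check\xi}\mid\Gamma_{\eta,\check\eta}\,\check p_{\check\eta,\check\xi},\qquad
p_{\eta,\xi}\mid\Gamma_{\eta,\check\eta}\,\check\Gamma_{\check\eta,\xi}.
\end{equation}

\begin{definition}
Take $U=\ft$ in \eqref{eq:semiflat}. Let $\mathcal B(\eta,\xi)\subset\mathcal T\rtimes W$ consist of the series $\sum_{w\in\tW}f_ww$ with $p_{\eta,w\xi}\mid f_w$. Let $\mathcal P(\eta,\check\eta)\subset\mathcal S\rtimes W$ consist of the sums $\sum_{w\in W}\psi_ww$ with $\Gamma_{\eta,w\check\eta}\mid\psi_w$. Define $\check{\mathcal B}$ and $\check{\mathcal P}$ symmetrically, and put
\[
\cL_0=\begin{pmatrix}\mathcal B&\mathcal P\\\check{\mathcal P}&\check{\mathcal B}\end{pmatrix}\subset\cL^\reg.
\]
Write $\one$ and $\check\one$ for the units of the diagonal blocks.
\end{definition}

Divisibility is a closed condition. By \eqref{eq:equiv} and \eqref{eq:div2}, $\cL_0$ is therefore a Fr\'echet Arens--Michael algebra, in the topology given by $U=\ft$.

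\begin{lemma}\label{lem:Benv}
We have $\mathcal B=\widehat\B$.
\end{lemma}

\begin{proof}
Let $\sum h_wp_{\eta,w\xi}w\in\mathcal B$. By Lemma \ref{lem:division}, $\sum_w\exp(\rho|w|)\|h_w\|_K<\infty$ for all $\rho,K$, and these seminorms define the topology of $\mathcal B$. In particular, $\B$ is dense. Cut the segment from $\eta$ to $w\xi$ into pieces of bounded length. This writes $p_{\eta,w\xi}w$ as a product of $O(1+|w|)$ elements of a fixed finite set. Any submultiplicative seminorm on $R$ is bounded by $C\|\cdot\|_K$ for some $C,K$. Hence every submultiplicative seminorm on $\B$ is continuous.
\end{proof}

\subsection{Invertibility of the bimodule}

For $\theta\in\ft^*$, put $\psi_\theta=\exp(\sqrt{-1}\theta(t))\psi$. The coefficient of $\tau_\lambda$ in $\psi_\theta\cdot\phi_{-\theta}$ is $\exp(\sqrt{-1}\theta(\lambda))$ times its coefficient in $\psi\cdot\phi$. Average over a fundamental parallelepiped of the lattice $2\pi(aY)^*$. This gives
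\begin{equation}\label{eq:average}
\int\psi_\theta\cdot\phi_{-\theta}\,d\theta=\Per(\psi\phi)\in\cO(T).
\end{equation}
The integral of $\psi_\theta\otimes\phi_{-\theta}$ exists in the completed projective tensor product.

\begin{lemma}\label{lem:lift}
Let $t_0\in V$ and $\eta\in\ft^\circ$. Let $\check\eta$ be an object of $\check\A$ sufficiently close to $\re t_0-\eta$. Let $f$ be an entire function, bounded on horizontal strips, with $f(t_0)\ne0$. Then there are $\psi,\phi\in\mathcal S$, divisible by $\Gamma_{\eta,\check\eta}$ and $\check\Gamma_{\check\eta,\eta}$ respectively, with $\Per(f\psi\phi)(t_0)\ne0$.
\end{lemma}

\begin{proof}
Put $\check\eta_0=\re t_0-\eta$. Since $\re m_i=\epsilon_i-\check\epsilon_i$,
\[
\re u_i(t_0)=\big[\chi_i(\eta)+\epsilon_i-c_i(\eta)\big]+b-\big[-\chi_i(\check\eta_0)+\check\epsilon_i-\check c_i(\check\eta)\big].
\]
The first bracket lies in $(0,a)$. The second lies in $[0,b]$, because $\check\eta_0$ is in the closure of the matter chamber of $\check\eta$. Thus $0<\re u_i(t_0)<a+b$ for all $i$. It follows that neither $\Gamma_{\eta,\check\eta}$ nor $\check\Gamma_{\check\eta,\eta}$ vanishes at $t_0$.

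Multiply each of these two functions by $\exp(-Q^2-CQ)$, where $Q=\langle t-t_0,t-t_0\rangle$ and $C>0$. The growth bound on $\mathsf g$ shows that the products $\psi,\phi$ lie in $\mathcal S$. As $C\to\infty$, the value $\Per(f\psi\phi)(t_0)$ tends to $(f\,\Gamma_{\eta,\check\eta}\check\Gamma_{\check\eta,\eta})(t_0)\ne0$.
\end{proof}

\begin{proposition}\label{prop:full}
The idempotents $\one$ and $\check\one$ are topologically full in $\cL_0$.
\end{proposition}

\begin{proof}
Fix $\eta$. Let $J$ be the ideal of all $h\in\cO(T)$ such that $h1_\eta$ is in the image of the multiplication map $\mathcal P\mathbin{\widehat\otimes}\check{\mathcal P}\to\mathcal B$. It is the image of a closed subspace of $\cO(T)\times(\mathcal P\mathbin{\widehat\otimes}\check{\mathcal P})$. By \eqref{eq:average} and Lemma \ref{lem:lift}, it has no common zero. Lemma \ref{lem:cartan} gives $1\in J$.

Every element of a projective tensor product of Fr\'echet spaces has the form $\sum\lambda_jx_j\otimes y_j$, with $\sum|\lambda_j|<\infty$ and $x_j,y_j$ bounded. Summing over $\eta$, we see that $\check\one$ is topologically full. The statement for $\one$ is symmetric.
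\end{proof}

\subsection{Demazure operators on the two sides}

Let $\mathcal F\subset\cL^\reg$ be the image of the map
\begin{equation}\label{eq:F}
\cL_0\oplus(\cL_0\mathbin{\widehat\otimes}\cL_0)^{\oplus r}\to\cL^\reg,\qquad\big(x_0,(x_l\otimes y_l)_l\big)\mapsto x_0+\sum_lx_l\,\partial_l\,y_l.
\end{equation}
With the quotient topology, $\mathcal F$ is a Fr\'echet $\cL_0$-bimodule containing $\F$. Define $\check{\mathcal F}$ in the same way from the Demazure operators of $\check\A$.

\begin{proposition}\label{prop:transport}
We have $\mathcal F=\check{\mathcal F}$ as Fr\'echet bimodules.
\end{proposition}

\begin{proof}
By symmetry and the closed graph theorem, it suffices to show that each $\partial_\beta\in\A(\zeta,\zeta)$ lies in $\check{\mathcal F}$. Write $\beta=\alpha-c$, and consider the ideal
\[
J=\{h\in\cO(T):\partial_\beta h\in\check{\mathcal F}\}.
\]
As before, it is a continuous image of a Fr\'echet space. It contains $1-z^\beta$, since $\partial_\beta(1-z^\beta)=1+z^{-\beta}s_\beta$ as operators. By Lemma \ref{lem:cartan}, it remains to treat the points $t_0$ with $z^\beta(t_0)=1$.

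At such a point, $\alpha(t_0)=c+\check c$ with $\check c\in b\Z$. The point $\re t_0-\zeta$ lies on the wall of the dual affine root $\check\beta=\alpha-\check c$. Choose an object $\check\zeta$ on this wall and close to that point. Put $\kappa=\alpha(t)-c-\check c$, and let $\sigma$ be the reflection of $V$ in the hyperplane $\kappa=0$. Then
\[
z^\beta=\ee(\kappa/b),\qquad\check z^{\check\beta}=\ee(\kappa/a),\qquad s_\beta\cdot\psi=\sigma(\psi)\cdot s_{\check\beta}.
\]
By \eqref{eq:equiv}, the function $\Gamma=\Gamma_{\zeta,\check\zeta}$ is $\sigma$-invariant. For $\psi\in\mathcal S$ divisible by $\Gamma$, we have in $\cL^\reg$
\begin{equation}\label{eq:transport}
\partial_\beta\cdot\Big(\frac{1-z^\beta}\kappa\,\psi\Big)=\Big(\frac{1-\check z^{\check\beta}}\kappa\,\psi\Big)\cdot\check\partial_{\check\beta}+\frac{\psi-z^{-\beta}\sigma(\psi)}\kappa\cdot s_{\check\beta}.
\end{equation}
Indeed, both sides equal $\kappa^{-1}\psi-\kappa^{-1}z^{-\beta}\sigma(\psi)\cdot s_{\check\beta}$.

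The three fractions in \eqref{eq:transport} give entire functions divisible by $\Gamma$. For the last one, write $\psi=\Gamma h$ and note that $h-z^{-\beta}\sigma(h)$ vanishes on $\kappa=0$. By the Cauchy estimates, these functions lie in $\mathcal S$ and depend continuously on $\psi$. Thus the left side of \eqref{eq:transport} is an element of $\check{\mathcal F}$ depending continuously on $\psi$.

Now replace $\psi$ by $\psi_\theta$, multiply on the right by $\phi_{-\theta}$, and use \eqref{eq:average}. We obtain $\Per(f\psi\phi)\in J$, where $f=(1-z^\beta)/\kappa$ and $\phi$ is any element of $\mathcal S$ divisible by $\check\Gamma_{\check\zeta,\zeta}$. Since $f(t_0)\ne0$, Lemma \ref{lem:lift} provides an element of $J$ which does not vanish at $t_0$.
\end{proof}

\section{The mirror theorem}\label{sec:mirror}

We can now prove the main result.

\begin{theorem}\label{thm:morita}
For every datum satisfying Assumption \ref{assumption}, there is an Arens--Michael algebra $\cL$ with complementary, topologically full idempotents $\one,\check\one$ such that
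\[
\one\cL\one=\widehat\A,\qquad\check\one\cL\check\one=\widehat{\check\A}.
\]
Consequently, $\A$ and $\check\A$ have equivalent categories of Banach modules, and of finite-dimensional modules. Each envelope is the full algebra of continuous endomorphisms of the bimodule $\one\cL\check\one$ that commute with the other.
\end{theorem}

Proposition \ref{prop:transport} is an identity of difference operators away from the walls, whereas a Banach module may be supported on the walls. Subsection \ref{ss:first} bridges this gap, and Subsection \ref{ss:proofmain} completes the proof. The last two subsections pass to the spherical algebras.

\subsection{First order operators on Banach modules}\label{ss:first}

\begin{lemma}\label{lem:first}
Let $y\in\mathcal B\oplus(\mathcal B\mathbin{\widehat\otimes}\mathcal B)^{\oplus r}$. If the expression \eqref{eq:F} for $y$ vanishes in $\cL^\reg$, then it vanishes in $\widehat\A$.
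\end{lemma}

\begin{proof}
\textbf{Case (1): $\hbar$ is irrational.}
Consider one block $(\eta,\xi)$. We may assume that $\eta,\xi$ lie on no wall. Normalize affine roots to have positive linear part. Call $(\beta,w)$ \emph{separating} if the wall of $\beta$ separates $\eta$ from $w\xi$. Exactly one of $(\beta,w)$ and $(\beta,s_\beta w)$ is separating. For a separating pair, let $\zeta\in\ft^\circ$ be the point where a slightly perturbed segment from $\eta$ to $w\xi$ meets the wall, and put
\[
r_{\beta,w}=p_{\eta,\zeta}\,\partial_\beta\,p_{\zeta,w\xi}\,w.
\]

Let $\zeta_l$ be the object at which $\partial_l$ acts. The expression for $y$ is an element of $\mathcal B$ plus a sum of terms
\[
f\,p_{\eta,v\zeta_l}\,v\cdot\partial_l\cdot f'\,p_{\zeta_l,v'\xi}\,v'\qquad(f,f'\in\cO(T),\ v,v'\in\tW).
\]
The products $\|f\|_K\|f'\|_K$ are summable against $\exp(\rho|v|+\rho|v'|)$ for all $K,\rho$. In each term, use \eqref{eq:linear} to move $v$ to the right, to move $f'$ to the left, and to make the resulting pair $(\beta,w)$ separating. Then apply Lemma \ref{lem:slide}. These steps multiply and divide by $O(1+|v|+|v'|)$ linear factors, and $|w|=O(1+|v|+|v'|)$. By Lemma \ref{lem:division} they preserve summability. So, both in $\cL^\reg$ and in $\widehat\A$, the expression equals
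\begin{equation}\label{eq:normal}
y_0+\sum_{(\beta,w)\text{ separating}}h_{\beta,w}\,r_{\beta,w},\qquad y_0\in\mathcal B,\quad\sum\exp(\rho|w|)\|h_{\beta,w}\|_K<\infty\ \text{ for all }K,\rho.
\end{equation}

Fix $w$. Take the coefficient of $w$ in $\cL^\reg$ and divide it by $p_{\eta,w\xi}$. We obtain
\[
g_0+\sum_\beta\frac{g_\beta}{1-z^\beta}=0\qquad\text{for }\im t\in\ft^\reg,
\]
where $g_0,g_\beta\in\cO(T)$. Here $g_\beta=h_{\beta,w}$ if $(\beta,w)$ is separating. Otherwise $g_\beta$ is, up to sign, $h_{\beta,s_\beta w}$ times $O(1+|w|+|s_\beta w|)$ linear factors. Hence $\sum_\beta\|g_\beta\|_K<\infty$.

Let $\beta$ have linear part $\alpha$. Choose $t_0$ with $z^\beta(t_0)=1$ and with $\alpha'(\im t_0)\ne0$ for all roots $\alpha'\ne\pm\alpha$. Approach $t_0$ along $t_0+\sqrt{-1}\,\R_{>0}\,\alpha^\vee$, so that $z^\beta=x$ is real and tends to $1$ from below. Multiply the equation by $1-x$. The terms with a different linear part tend to zero uniformly. Each other affine root with linear part $\alpha$ acquires a factor $(1-x)/(1-q^jx)$ with $j\ne0$. This factor has modulus at most $1$, and it tends to $0$ because $q^j\ne1$. Dominated convergence gives $g_\beta(t_0)=0$.

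Such points $t_0$ are dense in $\{z^\beta=1\}$. Therefore each $h_{\beta,w}$ is divisible by $1-z^\beta$. Since $(1-z^\beta)r_{\beta,w}\in\B$, Lemma \ref{lem:division} shows that \eqref{eq:normal} comes from one element of $\mathcal B$, both in $\cL^\reg$ and in $\widehat\A$. That element is zero, as $\mathcal B$ injects into $\cL^\reg$.

\textbf{Case (2): $q$ is a primitive $k$-th root of unity.}
For $\lambda\in kaY$, the polynomial
\[
p_{\eta,\eta+\lambda}=\prod_i(1-\mu_i^kz^{k\chi_i})^{\max(0,-\chi_i(\lambda)/ka)}
\]
does not depend on $\eta$. Let $\mathsf C_0$ be the commutative domain spanned by the elements $z^{k\chi}p_{\eta,\eta+\lambda}\tau_\lambda$, for weights $\chi$ and $\lambda\in kaY$. Then $\mathsf C=\mathsf C_0^W$ is central in $\A$.

The product of $p_{\eta,\eta+\lambda}\tau_\lambda$ and $p_{\eta,w\xi}w$ equals $p_{\eta,w\xi+\lambda}\tau_\lambda w$, provided that $-\chi_i(\lambda)$ and $c_i(\eta)-c_i(w\xi)$ never have opposite signs. Apply Gordan's lemma to each of the finitely many sign patterns. It shows that $\mathsf C_0$ is finitely generated and that $\B$ is a finite $\mathsf C_0$-module. By Noether's theorem, $\mathsf C$ is finitely generated and $\B$ is finite over $\mathsf C$. Hence so is $\F$.

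Put $Z=\Spec\mathsf C$. The functor $F\mapsto F^{\rm an}=\cO(Z)\otimes_{\mathsf C}F$ takes a finite module to the global sections of its analytification, and it is exact by Theorem B. The algebra $\B^{\rm an}$ is the envelope of $\B$, so it equals $\mathcal B$. Thus $y$ defines an element $\bar y\in\F^{\rm an}$, which determines both of the values in question.

Put $\delta=\prod_\alpha(1-z^{k\alpha})\in\mathsf C$. Multiplication by $\delta$ is an injection $\F\to\B$, hence an injection $\F^{\rm an}\to\mathcal B$. Since $\delta\bar y\in\mathcal B$ vanishes in $\cL^\reg$, it is zero. So $\bar y=0$.
\end{proof}

\subsection{Proof of modular duality}\label{ss:proofmain}

\begin{proof}[Proof of Theorem \ref{thm:morita}]
An \emph{admissible module} is a Banach $\cL_0$-module $\mathbb M$, together with a continuous $\cL_0$-bimodule map $\mathcal F\to\End(\mathbb M)$ extending the action of $\cL_0$. By Proposition \ref{prop:transport}, this notion is symmetric in the two data. We claim that $\mathbb M\mapsto\one\mathbb M$ is an equivalence from admissible modules to Banach $\A$-modules.

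If $\mathbb M$ is admissible, restrict the bimodule map to $\F$. By Proposition \ref{prop:pres}(2), this makes $\one\mathbb M$ a Banach $\A$-module.

Conversely, let $M$ be a Banach $\A$-module. It is a $\mathcal B$-module by Lemma \ref{lem:Benv}. By Proposition \ref{prop:full} and Lemma \ref{lem:morita}, $M=\one\mathbb M$ for an essentially unique Banach $\cL_0$-module $\mathbb M$. Let $\partial_l$ act on $\mathbb M$ through its action on $M$, and by zero on $\check\one\mathbb M$. Every element of the source of \eqref{eq:F} then defines an operator on $\mathbb M$.

Suppose the element maps to zero in $\cL^\reg$, and let $F$ be its operator. For $x\in\one\cL_0$ and $x'\in\cL_0\one$, the operator $xFx'$ is given by an expression with coefficients in $\mathcal B$. It vanishes by Lemma \ref{lem:first}. Since $\one$ is topologically full, $F=0$. We have therefore defined a continuous map $\mathcal F\to\End(\mathbb M)$, and $\mathbb M$ is admissible.

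The two constructions are mutually inverse, on objects and on morphisms, because $1$ and the $\partial_l$ generate $\mathcal F$ topologically. This proves the claim. By symmetry, admissible modules are also equivalent to Banach $\check\A$-modules.

Let $\cL$ be the closed algebra generated by $\mathcal F$ in $\prod_{\mathbb M}\End(\mathbb M)$, where $\mathbb M$ runs over representatives of the separable admissible modules. The idempotents $\one,\check\one$ remain topologically full in $\cL$. This algebra is generated topologically by $\cL_0$ and the $\partial_l$. As $\one\cL_0\one=\mathcal B$, the image of $\A$ is dense in $\one\cL\one$. By the claim, the topology of this corner is defined by the operator norms on all separable Banach $\A$-modules. Hence $\one\cL\one=\widehat\A$. The other corner is treated symmetrically, and the remaining assertions follow from Lemma \ref{lem:morita}.
\end{proof}

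\subsection{Spherical algebras at generic masses}

From now on, assume that $\pi_1(G)$ is torsion-free. Then $R$ is free over $R^W$, and $R$ and the finite Demazure operators generate $\End_{R^W}(R)$ \cite{HLS}. The element $e$ is a rank one idempotent of this matrix algebra. Therefore
\begin{equation}\label{eq:steinberg}
1_0\in\A(0,0)\,e\,\A(0,0).
\end{equation}

\begin{corollary}\label{cor:generic}
Suppose that $a$, $b$ and the masses $m_j$ of the summands $N_j$ are linearly independent over $\Q$. Then the envelopes of $\A^\sph$ and $\check\A^\sph$ are Morita equivalent.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:morita} and symmetry, it suffices to show that $e$ is full in $\A$. Fix an object $\eta$. The objects $\lambda\in aY$ are isomorphic to $0$. So by \eqref{eq:steinberg}, the ideal $\A e\A$ contains $p_{\eta,\lambda}p_{\lambda,\eta}1_\eta$ for every such $\lambda$. We show that these polynomials have no common zero $t_0$.

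The factor of the matter wall $\chi_i+\epsilon_i=c$ vanishes at $t_0$ exactly when $\chi_i(t_0)+m_i-c\in b\Z$. Choose a $\Q$-linear map $\pi\colon\C\to\R$ with $\pi(a)=a$, $\pi(b)=0$ and $\pi(m_j)=\epsilon_j$. Applying $\pi$ shows that all the walls whose factors vanish at $t_0$ pass through the point $\pi(t_0)\in\ft$. The region cut out by these walls which contains $\eta$ is thus an open cone, and so it contains some $\lambda\in aY$. For this $\lambda$, we have $(p_{\eta,\lambda}p_{\lambda,\eta})(t_0)\ne0$.
\end{proof}

\subsection{The mirror isomorphism at level $k$}

The next lemma uses the Poisson order argument of Brown--Gordon \cite{BG}.

\begin{lemma}\label{lem:smooth}
If $q=1$ and $X$ is a smooth symplectic variety, then $e$ is full in $\A$.
\end{lemma}

\begin{proof}
Let $\mathfrak z$ be the center of $\A$. We first show that the map $\mathfrak z\to\A^\sph$, $c\mapsto ce$, is surjective. By specialization, we may take the $\mu_i$ to be indeterminates. Each element of $\A^\sph$ is $ce$ for a $W$-invariant element $c=\sum f_\lambda\tau_\lambda$, which is central in $\K$. By \eqref{eq:steinberg}, $c\in\A(0,0)$. At $q=1$ the polynomial $p_{\eta,\eta+\lambda}$ does not depend on $\eta$. So \eqref{eq:cap} gives $c\in\A(\eta,\eta)$ for all $\eta$, and $c\in\mathfrak z$.

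The ideal $\A e\A$ contains the elements $p_{\eta,0}p_{0,\eta}1_\eta$. It therefore contains a nonzero element $\delta\in R^W$, which is central and is not a zero divisor. If $c\in\mathfrak z$ and $ce=0$, then $c\delta=0$, so $c=0$. Hence $\mathfrak z\cong\C[X]$.

Lift $c\in\mathfrak z$ to an element $\tilde c$ of the flat family in $q$. Replacing $\tilde c$ by $e\tilde ce+(1-e)\tilde c(1-e)$, we may assume that it commutes with $e$. The derivation $(q-1)^{-1}[\tilde c,\cdot\,]\big|_{q=1}$ of $\A$ preserves $\A e\A$ and $\mathfrak z$, and on $\mathfrak z$ it is the Poisson bracket with $c$. Thus $\mathfrak z\cap\A e\A$ is a nonzero Poisson ideal. On a connected smooth symplectic variety, such an ideal is the unit ideal.
\end{proof}

Now take $(a,b)=(1,k)$. Then $q=\ee(1/k)$, $\check q=1$ and $\check\mu_i=\mu_i^{-k}$. Put $\check X=\Spec\check\A^\sph$.

\begin{theorem}\label{thm:mirror}
Suppose that $\pi_1(G)$ is torsion-free and that $\check X$ is a smooth symplectic variety. Then $e\cL\check e$ is the space of sections of a holomorphic vector bundle $\check E^{(k)}$ of rank $k^n$ on $\check X$, and left multiplication gives an algebra isomorphism
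\[
\widehat{\A^\sph}\xrightarrow{\ \sim\ }H^0(\check X,\End\check E^{(k)})=H^*(\check X,\End\check E^{(k)}).
\]
The map $x\mapsto\check E^{(k)}_x$ is a bijection from $\check X$ to the isomorphism classes of simple $\A^\sph$-modules.
\end{theorem}

\begin{proof}
\textbf{Step (1): The bundle.}
By Lemma \ref{lem:smooth}, $\check e$ is full in $\check\A$. So $\check e$ is topologically full in $\cL$, and $\check e\cL\check e=\cO(\check X)$. Write $\one=\sum_j\lambda_j\psi_j\phi_j$, with bounded sequences $\psi_j\in\one\cL\check e$ and $\phi_j\in\check e\cL\one$.

The matrix $\Pi=(\lambda_i\phi_i\psi_j)_{i,j}$ is a holomorphic family of nuclear idempotents on $\ell^1$, parametrized by $\check X$. A nuclear idempotent has finite rank, so the images form a holomorphic vector bundle $E$. The map $\psi\mapsto(\lambda_i\phi_i\psi)_i$ identifies $\one\cL\check e$ with $H^0(\check X,E)$. Its inverse is $(f_j)\mapsto\sum_j\psi_jf_j$; this series converges because $f=\Pi f$ gives $f_j=O(|\lambda_j|)$ uniformly on compact sets.

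Since $\check X$ is Stein, Lemma \ref{lem:morita}(2) gives $\widehat\A=H^0(\check X,\End E)$, and higher cohomology vanishes. By Lemma \ref{lem:morita}(1), the finite-dimensional simple $\A$-modules are exactly the fibers of $E$. Put $\check E^{(k)}=eE$.

\textbf{Step (2): The rank.}
Invert the central element $\prod_\alpha(1-z^{k\alpha})\prod_{\chi_i\ne0}(1-\mu_i^kz^{k\chi_i})$. Then $\A$ becomes a matrix algebra over the corresponding localization of $R\rtimes\tW$. The simple modules of the quantum torus $R\rtimes aY$ have dimension $k^n$. Induce one with generic central character to $R\rtimes\tW$. The result is simple, and $e$ acts on it with rank $k^n$. So one fiber of $\check E^{(k)}$ has dimension $k^n$. As $\check X$ is connected, all fibers do.

\textbf{Step (3): The spherical algebra.}
The algebra $\A$ is finitely generated. It satisfies a polynomial identity, because $\K$ is finite over its center. Hence all its simple modules are finite-dimensional \cite[Theorem 13.10.3]{MR}. By Steps (1) and (2), none of them is killed by $e$. Thus $e$ is full, and Lemma \ref{lem:morita} gives
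\[
\widehat{\A^\sph}=e\widehat\A e=H^0(\check X,\End\check E^{(k)}).
\]
The description of the simple $\A^\sph$-modules follows from Step (1) and the fullness of $e$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg and I. Mirkovi\'c, \emph{Equivariant homology and K-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

\bibitem{BEF} A. Braverman, P. Etingof and M. Finkelberg, \emph{Cyclotomic double affine Hecke algebras}, arXiv:1611.10216.

\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem{BG} K. Brown and I. Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003).

\bibitem{CLLSY} K. Chan, N. C. Leung, Q. Li, Y.-H. Suen and Y. Yau, \emph{Brane quantization and SYZ mirror symmetry}, arXiv:2604.26292.

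\bibitem{Dem} M. Demazure, \emph{D\'esingularisation des vari\'et\'es de Schubert g\'en\'eralis\'ees}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).

\bibitem{Fad} L. Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett. Math. Phys. 34 (1995).

\bibitem{FG} V. Fock and A. Goncharov, \emph{The quantum dilogarithm and representations of quantum cluster varieties}, Invent. Math. 175 (2009).

\bibitem{GMNY} D. Gaiotto, G. Moore, A. Neitzke and F. Yan, \emph{Commuting line defects at $q^N=1$}, arXiv:2307.14429.

\bibitem{GMW} B. Gammage, M. McBreen and B. Webster, \emph{Homological mirror symmetry for hypertoric varieties II}, arXiv:1903.07928.

\bibitem{Gan} I. Ganev, \emph{Quantizations of multiplicative hypertoric varieties at a root of unity}, arXiv:1412.7211.

\bibitem{GJS} I. Ganev, D. Jordan and P. Safronov, \emph{The quantum Frobenius for character varieties and multiplicative quiver varieties}, arXiv:1901.11450.

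\bibitem{GW} S. Gukov and E. Witten, \emph{Branes and quantization}, Adv. Theor. Math. Phys. 13 (2009).

\bibitem{HLS} M. Harada, G. Landweber and R. Sjamaar, \emph{Divided differences and the Weyl character formula in equivariant K-theory}, Math. Res. Lett. 17 (2010).

\bibitem{KO} A. Kapustin and D. Orlov, \emph{Remarks on A-branes, mirror symmetry, and the Fukaya category}, J. Geom. Phys. 48 (2003).

\bibitem{Kly} D. Klyuev, \emph{Residue construction of quantized Coulomb branches}, arXiv:2608.01379.

\bibitem{Lon} G. Lonergan, \emph{A remark on descent for Coxeter groups}, arXiv:1707.01156.

\bibitem{MR} J. McConnell and J. Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem{Obl} A. Oblomkov, \emph{Double affine Hecke algebras and Calogero--Moser spaces}, Represent. Theory 8 (2004).

\bibitem{Pir} A. Pirkovskii, \emph{Arens--Michael envelopes, homological epimorphisms, and relatively quasi-free algebras}, Trans. Moscow Math. Soc. 69 (2008).

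\bibitem{Clu} \emph{Representations of quantum cluster algebras via branes and mirror symmetry}, preprint, arXiv:2612.09443.

\bibitem{Rie} M. Rieffel, \emph{$C^*$-algebras associated with irrational rotations}, Pacific J. Math. 93 (1981).

\bibitem{Sal} M. Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. 88 (1987).

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is T-duality}, Nuclear Phys. B 479 (1996).

\bibitem{SY} Y.-H. Suen and Y. Yau, \emph{Brane quantization of $A_n$-resolutions}, arXiv:2606.24249.

\bibitem{Tel} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).

\bibitem{VV} M. Varagnolo and E. Vasserot, \emph{Double affine Hecke algebras at roots of unity}, Represent. Theory 14 (2010).

\bibitem{Web1} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.

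\bibitem{Web2} B. Webster, \emph{Coherent sheaves and quantum Coulomb branches I: tilting bundles from integrable systems}, arXiv:1905.04623.

\end{thebibliography}

\end{document}
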